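\documentclass[11pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cI}{\mathcal I}
\newcommand{\one}{\mathbf 1}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\ngl}{\mathrm{neg}}
\newcommand{\capa}{\operatorname{cap}}

\title{Chemical distance and resistance for the critical\\ metric graph GFF in dimension six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
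We study critical level-set clusters of the Gaussian free field (GFF) on the metric graph of $\Z^6$, which is the upper critical dimension. Given that two points at distance $N$ are connected, we show that their chemical distance is of order $N^2(\log N)^{-1/4}$ and that their effective resistance is of order $N^2(\log N)^{-1/3}$, and we find the joint limit law. We deduce the Alexander--Orbach conjecture for this model in dimension six, together with its logarithmic correction: the random walk on the incipient infinite cluster returns to its starting point at time $2m$ with probability of order $m^{-2/3}(\log m)^{-1/18}$.\\
\noindent\textbf{Keywords.} Gaussian free field, chemical distance, effective resistance, Alexander--Orbach conjecture.
\end{abstract}

\section{Introduction}
This paper concerns the intrinsic geometry of large critical clusters of the metric graph GFF in dimension six. We find that chemical distance and effective resistance both have the mean-field exponent, but carry different logarithmic corrections. We first describe the model.

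Let $X$ be the continuous-time simple random walk on $\Z^6$ with jump rate one. Let $p_t(x)=\PP_0(X_t=x)$ and $G=\int_0^\infty p_t\,dt$. The metric graph of $\Z^6$ is the union of the unit segments joining neighboring vertices. To construct the metric graph GFF $\phi$, sample the centered Gaussian field on $\Z^6$ with covariance $G(x-y)$, and interpolate along the edges with independent bridges of a Brownian motion with variance $12$ at time $1$. The level $0$ is critical for level-set percolation \cite{Lupu}.

A \emph{cluster} is a component of $\{\phi\ne0\}$ that contains a vertex. We write $\cC_x$ for the cluster of $x$, and $x\lr y$ if $y\in\cC_x$. By symmetry, our theorems are unchanged if only positive clusters are kept. Give each edge length one and resistance one. For $x\lr y$, let $D(x,y)$ and $R(x,y)$ be the distance and the effective resistance between $x$ and $y$ inside $\cC_x$. These are also the graph distance and the resistance in the graph formed by the edges entirely contained in $\cC_x$.

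\begin{theorem}\label{thm:dist}
There exist $c_D,c_R\in(0,\infty)$ such that under $\PP(\,\cdot\mid0\lr x)$, as $|x|\to\infty$,
\[
\left(\frac{D(0,x)}{|x|^2(\log|x|)^{-1/4}},\ \frac{R(0,x)}{|x|^2(\log|x|)^{-1/3}}\right)\longrightarrow(c_D\zeta,\ c_R\zeta)\quad\text{in law},
\]
where $\zeta$ has density $9t^{-3}e^{-3/t}$ on $(0,\infty)$.
\end{theorem}

In particular, the ratio $R/D$ decays like $(\log|x|)^{-1/12}$.

As $|x|\to\infty$, the measures $\PP(\,\cdot\mid0\lr x)$ converge locally to a measure $\PP_{\rm IIC}$ (see \cite{Werner} and Section~\ref{sec:bridge}). Under it, the graph $\cC_0$ is called the incipient infinite cluster. Let $\mathsf p_m$ be the probability, given $\cC_0$, that the discrete-time simple random walk on $\cC_0$ started at $0$ is at $0$ after $m$ steps.

\begin{theorem}\label{thm:AO}
There exist $c,C>0$ such that for all $m\ge2$ and $K\ge1$,
\begin{equation}\label{eq:AO}
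\PP_{\rm IIC}\left(K^{-1}\le m^{2/3}(\log m)^{1/18}\,\mathsf p_{2m}\le K\right)\ge1-CK^{-c}-C(\log m)^{-c}.
\end{equation}
Moreover, the spectral dimension $-2\lim_{m\to\infty}\log\mathsf p_{2m}/\log m$ equals $4/3$ almost surely.
\end{theorem}

The value $4/3$ was conjectured by Alexander and Orbach \cite{AO}. It was proved for high-dimensional Bernoulli percolation in \cite{KN}, building on \cite{BJKS}. For the metric graph GFF it was proved in high dimensions in \cite{GN} and for $d>6$ in \cite{GJ}. In dimension six, Cai and Ding \cite{CD} showed that the one-arm probability is $N^{-2+o(1)}$, and Gao \cite{Gao} recently found its order, $N^{-2}(\log N)^{1/2}$; see also \cite{RSZ}. Logarithmic corrections for long-range percolation were obtained in \cite{Hut}. To our knowledge, the corrections for distance, resistance and return probability had not been determined for any percolation model with upper critical dimension six. For Bernoulli percolation, a non-rigorous expansion \cite{SJ} predicts the exponents $1/6$ and $4/21$ in place of our $1/4$ and $1/3$.

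We use the exploration martingale of Ding, Wirth and Wu \cite{DWW}, which goes back to \cite{LW,DW}. Its quadratic variation is a hitting probability of the explored set, and this lets us localize clusters and control their volume. By Dynkin's isomorphism, used as in Werner's switching identity \cite{Werner}, a large cluster is a random walk path together with the clusters that it hits. We compute the hitting probabilities by adapting Lawler's method for walks in four dimensions \cite{Lawler}. It turns out that a stretch of the path of duration $a$ is bypassed by a second path of duration $b$ at rate
\[
\frac{da\,db}{(a+b)^3\log(a+b)}.
\]
Such a cycle replaces $a$ by $a\wedge b$ for the distance and by $ab/(a+b)$ for the resistance, and averaging gives the two exponents. This last step is a rigorous counterpart of the one-loop computation in \cite{SJ}. Resistance along a four-dimensional walk was studied in \cite{Shi}.

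Section~\ref{sec:pre} collects our tools, and Section~\ref{sec:hit} computes the probability that a walk hits a large cluster. Theorem~\ref{thm:dist} is proved in Section~\ref{sec:dist}. Section~\ref{sec:rw} proves \eqref{eq:AO}, and the rest of Theorem~\ref{thm:AO} follows at once.

\begin{proof}[Proof of Theorem~\ref{thm:AO} assuming \eqref{eq:AO}]
Fix $\eta>0$ and apply the Borel--Cantelli lemma with $m=\lceil\exp((1+\eta)^k)\rceil$ and $K=\log m$. This gives the limit along the subsequence. Since $\mathsf p_{2m}$ is non-increasing, letting $\eta\to0$ gives the full limit.
\end{proof}

\subsection*{Discussion of future directions}
\begin{itemize}
\item Theorem~\ref{thm:dist} and \cite{Gao} suggest that $\cC_0$ reaches chemical distance $r$ with probability of order $r^{-1}(\log r)^{1/4}$. We do not prove this.
\item We expect the rescaled walk to converge to Brownian motion on a continuum random tree. A proof would need control of the resistance between all pairs of points at once.
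\item Our method needs cycles to be rare at each scale, so it does not apply when $d\le5$.
\end{itemize}

\section{Preliminaries}\label{sec:pre}
\textit{Notation.} Throughout, $n$ is a large real number, and
\[
s=\log n,\qquad h=\exp((\log s)^2),\qquad \T_A=[ns^{-A},ns^A].
\]
Here $A\geq1$ is arbitrary but fixed, and the constants $c,C$ may depend on it. A quantity is \emph{negligible}, written $\ngl$, if it is $O(s^{-k})$ for every $k$. An event is negligible if its probability is. Thus $s^Ch^{-c}=\ngl$, while $\log h=s^{o(1)}$.

We write $B(r)$ for the part of the metric graph within Euclidean distance $r$ of $0$. Sums over a subset $S$ of the metric graph run over its vertices, and $|S|$ is their number. We put $\mu(S)=\sum_{x\in S}|\phi_x|$ and $\mu_\cC(x)=|\phi_x|\one_{x\in\cC}$. A vertex is \emph{near} a set of vertices if it is within distance one of it.

\subsection{The walk and its cluster}
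We use standard random walk estimates \cite{LL}. In particular, for a constant $\gamma>0$,
\[
p_t(0)=\gamma t^{-3}(1+O(1/t)),\qquad p_t(x)\le C(1+t)^{-3},\qquad G(x)=c|x|^{-4}+O(|x|^{-6}).
\]
Unless another starting point is indicated, $X$ is two-sided with $X_0=0$. It is independent of $\phi$, and it is the trace on $\Z^6$ of a Brownian motion on the metric graph \cite{Lupu}. We run this Brownian motion on the clock of $X$, so that each excursion from the vertices takes place at a single instant. The excursions that do not cross an edge then form a Poisson process of marks, independent of $X$. We call the marked process \emph{the walk}. It is reversible and has stationary independent increments. In a given interval of length $t\ge\sqrt n$ it makes at most $2t$ jumps outside a negligible event, and we use this without comment.

For a set of times $I$, let $\Gamma(I)$ be the range of the Brownian motion during $I$. Let $\cG(I)$ be the union of $\Gamma(I)$ and the components of $\{\phi\neq0\}$ that meet it. The walk \emph{hits} a cluster $\cC$ at time $t$ if $\Gamma(\{t\})$ meets $\cC$. In that case some vertex of $\cC$ is near $X_t$. By the strong Markov property,
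\begin{equation}\label{eq:near}
\PP(x\text{ is near }X[t_1,t_2])\le C\int_{t_1}^{t_2+2}p_t(x)\,dt,\qquad0\le t_1\le t_2.
\end{equation}
If $\cG(I)$ meets $\cG(I')$, then either some cluster is hit during both $I$ and $I'$, or some vertex is near both $X(I)$ and $X(I')$. For intervals at distance $t$, the second possibility has probability at most $C/t$.

\subsection{Isomorphism theorems}
We use the following results of Lupu \cite{Lupu}. All clusters are bounded, and given $|\phi|$ their signs are independent and uniform. The field $\phi^2/2$ is the occupation field of a Poisson ensemble of loops, whose connected components are those of $\{\phi\ne0\}$. So a component contained in a set $S$ is also a component of the loops contained in $S$, with the same values of $|\phi|$. Finally, $\phi$ has the strong Markov property at compact optional sets. In particular, given the components that meet a fixed set, the field elsewhere is a zero-boundary GFF. Its absolute value is stochastically dominated by that of an independent copy of $\phi$. We refer to this as \emph{domination}.

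Let $\mathcal L^b$ be the local time of the Brownian motion during $[0,b]$, normalized so that at a vertex it is the time spent there by $X$. Put $\hat\phi=(\phi^2+2\mathcal L^b)^{1/2}$. Dynkin's isomorphism \cite[Chapter 8]{MR} and the independence of the signs give, for vertices $x,y$ and bounded $H\ge0$,
\begin{equation}\label{eq:dynkin}
\E\big[|\phi_x\phi_y|H(|\phi|);\,x\lr y\big]=\E\big[\phi_x\phi_yH(|\phi|)\big]=\int_0^\infty\E_x\big[H(\hat\phi);\,X_b=y\big]\,db .
\end{equation}
The equality of the outer terms extends to all $H\ge0$. The cluster of $x$ for $\hat\phi$ is $\cG[0,b]$.

The path measure in \eqref{eq:dynkin} has mass $G(x-y)$. Given the jump chain, the holding times are independent standard exponentials. For $x\ne y$, the first and last of them bound $\mathcal L_x^b$ and $\mathcal L^b_y$ from below. Taking $H$ to contain the factor $|\phi_x\phi_y|^{-1}$, we obtain for $x\ne y$
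\begin{align}
\E\big[(1+|\phi_x|)(1+|\phi_y|);\,x\lr y\big]&\le CG(x-y),\label{eq:two}\\
\E\big[1+|\phi_y|;\,x\lr y,\ |\phi_x|\le\eta\big]&\le C\eta^2G(x-y),\label{eq:small}\\
\PP\big(x\lr y,\ D(x,y)>k\big)&\le Ck^{-2}.\label{eq:long}
\end{align}
In \eqref{eq:small}, the holding time and the Gaussian term in $\hat\phi_x$ each contribute a factor $\eta$. In \eqref{eq:long}, the path must make more than $k$ jumps. The bounds \eqref{eq:two} and \eqref{eq:long} are trivial for $x=y$. From \eqref{eq:near} and \eqref{eq:two},
\begin{equation}\label{eq:first}
\E\big[|\phi_y|;\,y\in\cG[t,\infty)\big]\le\frac{C}{1+t+|y|^2},\qquad
\PP\big(\cG[-t,0]\cap\cG[t',\infty)\ne\emptyset\big)\le \frac{C(1+t)}{t'} .
\end{equation}

\begin{lemma}
Let $r,K\ge1$, $t_1\ge1$ and $0\le t_0\le t_1$. Then
\begin{align}
\PP\Big(\max_\cC\mu(\cC\cap B(r))>Kr^4\Big)&\le Ce^{-cK^2},\label{eq:max}\\
\PP\big(\mu(\cG[t_0,t_1]\cap B(r))>Kr^4\big)&\le C\Big(1+\frac{t_1}{1+t_0}\Big)^3e^{-cK^2}.\label{eq:mass}
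\end{align}
\end{lemma}
\begin{proof}
Given $|\phi|$, the variable $|\sum_{B(r)}\phi_x|$ is at least the maximum in \eqref{eq:max} with probability at least $1/2$. The sum is Gaussian with variance at most $Cr^8$, so \eqref{eq:max} holds.

Let $\mathfrak E$ be the event in \eqref{eq:max}, and let $B=B(K^2\sqrt{t_1})$. The walk $X$ leaves $B$ before time $3t_1$ with probability at most $Ce^{-cK^2}$. Otherwise, replace $\cG[t_0,t_1]$ by the larger set $\cG[t_0,t_0+b]$ and average over $b\in[t_1,2t_1]$. By \eqref{eq:dynkin}, the remaining probability in \eqref{eq:mass} is at most
\[
\frac{C}{t_1(1+t_0)^3}\,\E\Big[\Big(\sum_{x\in B}\phi_x\Big)^2;\,\mathfrak E\Big]\le\frac{CK^{16}t_1^3}{(1+t_0)^3}\,\PP(\mathfrak E)^{1/2}.\qedhere
\]
\end{proof}

\subsection{Exploration martingales}
Let $f\ge0$ be a summable function on $\Z^6$, and let $\cK$ be a compact optional set with $\sigma$-field $\cF_\cK$. Write $\mathrm{Hm}(y,\cdot\,;\cK)$ for the hitting distribution of $\cK$ by Brownian motion from $y$. Extend $G*f$ linearly to the edges, and set
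\[
M_\cK=\E\Big[\sum_yf(y)\phi_y\,\Big|\,\cF_\cK\Big],\qquad
Q_\cK=\sum_yf(y)\int(G*f)(v)\,\mathrm{Hm}(y,dv;\cK).
\]
By the Markov property, $Q_\cK$ is the decrease in the conditional variance of the observable. Hence
\begin{equation}\label{eq:QV}
\E M_\cK^2=\E Q_\cK .
\end{equation}
If $\cK_t$ is the closed ball of radius $t$ about $0$ in the intrinsic metric of $\overline{\cC_0}$, then $M_{\cK_t}$ is a continuous martingale with quadratic variation $Q_{\cK_t}-Q_{\{0\}}$; see \cite{DW} and \cite[Section 2.3]{DWW}.

For a cluster $\cC$, let $e_\cC\le1$ be the equilibrium measure of its vertex set, so that $G*e_\cC=1$ on these vertices. Let $\capa(\cC)$ be its total mass. The next bound is known \cite{DW,DPR}, and we recall the argument.

\begin{lemma}\label{lem:cap}
For $T\ge2$, we have $\E[|\phi_0|(\capa(\cC_0)\wedge T)]\le C\sqrt T$.
\end{lemma}
\begin{proof}
Take $f=\one_{\{z\}}/G(z)$. The martingale starts at $\phi_0/G(0)$ and never changes sign, and $Q_{\{0\}}\le1$. By the Dubins--Schwarz theorem, $\PP(Q_{\overline{\cC_0}}>t\mid\phi_0)\le C|\phi_0|/\sqrt t$ for $t\ge2$. Also $\liminf_{z\to\infty}Q_{\overline{\cC_0}}\ge\capa(\cC_0)$. Apply Fatou's lemma and integrate over $t$.
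\end{proof}

The only deeper result that we use is the following weak form of the one-arm estimate of \cite{Gao}:
\begin{equation}\label{eq:arm}
\PP(\cC_0\not\subset B(r))\le Cr^{-2}\log r,\qquad r\ge2.
\end{equation}

\begin{lemma}\label{lem:loc}
For $r\ge2$ and $t\ge1$,
\[
\PP(\cG[0,t]\not\subset B(r))\le Ctr^{-2}\log r,\qquad\PP(\cG[t,\infty)\cap B(r)\ne\emptyset)\le Cr^2t^{-1}(\log r)^2.
\]
\end{lemma}
\begin{proof}
The walk leaves $B(r/2)$ by time $t$ with probability at most $Ct/r^2$. The expected number of vertices near $X[0,t]$ is at most $Ct$. So \eqref{eq:arm} gives the first bound.

For the second, let $u(y)=\E[\phi_y^+;\,\cC_y\cap B(r)\ne\emptyset]$ for vertices with $|y|>r$. Let $\cK$ be the closure of the union of $B(r)$ and the negative components meeting it, and put $H(y)=\E[\phi_y\mid\cF_\cK]$. Next explore the positive components meeting $B(r)$. The martingale with observable $\phi_y$ then ends at $\phi_y$ if $y$ has been explored, and at $0$ otherwise. Hence $u=\E H^+$.

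The field vanishes on $\partial\cK\setminus B(r)$. So $H^+$, and with it $u$, is subharmonic at vertices with $|y|>r+1$. Also $u$ tends to zero at infinity. By \eqref{eq:arm} and a truncation of $\phi_y$ at $\log r$, we have $u(y)\le Cr^{-2}(\log r)^2$ for $|y|\ge2r$. The maximum principle improves this to $u(y)\le Cr^2(\log r)^2G(y)$.

By the FKG inequality and symmetry, $\PP(\cC_y\cap B(r)\ne\emptyset)\le Cu(y)$. Summing this against \eqref{eq:near} gives $Cr^2t^{-1}(\log r)^2$. Finally, $X[t,\infty)$ meets $B(2r+1)$ with probability at most $Cr^4/t^2$.
\end{proof}

\subsection{Network estimates}
From now on, $F$ denotes either $D$ or $R$. We put
\[
\Phi(a,b)=a\wedge b,\quad\kappa=\tfrac14\quad\text{if }F=D;\qquad\qquad\Phi(a,b)=\frac{ab}{a+b},\quad\kappa=\tfrac13\quad\text{if }F=R.
\]
Thus $\Phi$ is the rule for two edges in parallel. In both cases
\begin{equation}\label{eq:kappa}
\int_0^\infty\frac{a-\Phi(a,b)}{(a+b)^3}\,db=\frac\kappa a .
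\end{equation}
Let $F[t,t']$ be the value of $F$ between $X_t$ and $X_{t'}$ in $\cG[t,t']$. It is at most the number of jumps in $[t,t']$. It is subadditive, since $F$ is a metric that decreases when the network grows.

Two instants $t,t'$ are \emph{linked} if $\cG(\{t\})$ meets $\cG(\{t'\})$. We use the same word for instants of two different walks. A time $t$ is \emph{$\ell$-free} in an interval if that interval contains no linked instants $t_1\le t\le t_2$ with $t_2-t_1>\ell$.

Now consider pieces of walk, each of duration greater than $2\ell$, indexed by the edges $e$ of a finite connected simple graph $\Theta$ and joined at their endpoints as in $\Theta$. Each piece has its own set $\cG_e$ and value $F_e$. The \emph{window} of a node of $\Theta$ consists of the instants within time $\ell$ of it. Let $L$ be the total length of the ranges of the windows.

\begin{lemma}\label{lem:net}
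Suppose that any two linked instants on different pieces lie in the same window. Then the value of $F$ between two nodes in $\bigcup_e\cG_e$ differs by at most $C(\Theta)L$ from its value in the network $\Theta$ with edge lengths $F_e$.
\end{lemma}
\begin{proof}
Contracting a set of length $L$ lowers $F$ by at most $L$. For $R$, this holds because a unit current flow carries at most one unit through any segment. Contract the range of each window to a point.

A component of $\{\phi\ne0\}$ that meets two pieces is met only at instants of a single window. After the contraction it hangs from one point, both in the union and in each $\cG_e$, so it can be discarded. What remains of the sets $\cG_e$ are two-terminal networks that meet only at their terminals. Each is equivalent to one edge whose length is within $L$ of $F_e$. Since $F$ on $\Theta$ is $1$-Lipschitz in each edge length, the lemma follows.
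\end{proof}

\section{Estimates of hitting probabilities}\label{sec:hit}
Define
\[
w(t)=\E\big[|\phi_{X_{-t}}|;\,X_{-t}\in\cG[0,\infty)\big],\qquad\Lambda=\Lambda(n)=\int_0^nw(t)\,dt,\qquad\epsilon=s^{1/100}(1+\sqrt\Lambda).
\]
By \eqref{eq:first}, $\Lambda\le Cs$. We will show that once the walk hits a large cluster, it spends on average a $|\phi|$-weighted time $\Lambda$ in it. This turns hitting probabilities into expectations that \eqref{eq:dynkin} computes exactly.

Let $I=[t_1,t_2]\subset[0,ns^A]$. For a cluster $\cC$ hit during $I$, let $\tau_\cC$ be the first hitting time in $I$, and put $J_\cC=\int_I\mu_\cC(X_t)\,dt$. A weight $\Psi(\cC)\ge0$ is \emph{admissible} if it satisfies two conditions. First, it is determined by $\phi$ and the walk during $(-\infty,\tau_\cC]$. Second, $\Psi(\cC)\le\sum_{y\in\cC}(1+|\phi_y|)\nu(y)$, where $\nu\geq0$ depends only on the walk at negative times and $\bar\nu=\E\nu$ satisfies
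\begin{equation}\label{eq:nu}
\sup_y\bar\nu(y)\le s^An^{-2},\qquad\sum_y\bar\nu(y)\le s^An .
\end{equation}

\begin{proposition}\label{prop:hit}
Let $\Psi$ be admissible and $\eta\in(0,1)$. With sums over the clusters hit during $I$,
\begin{align}
\Big|\E\sum\Psi J-\Lambda\,\E\sum\Psi\Big|&\le\epsilon\,\E\sum\Psi+\ngl,\label{eq:hit1}\\
(\Lambda+\epsilon)\,\E\sum\Psi\one_{J\le\eta\Lambda}&\le(\eta\Lambda+2\epsilon)\,\E\sum\Psi+\ngl.\label{eq:hit2}
\end{align}
For given $A$, the errors are uniform in $I$, $\Psi$ and $\eta$.
\end{proposition}

We derive the consequences first, and prove the proposition in Section~\ref{sec:hitproof}.

\subsection{One visit and two visits}
\begin{corollary}\label{cor:Lambda}
For large $n$, we have $\epsilon\le s^{-1/5}\Lambda$ and $\Lambda^2=\gamma s\,(1+O(s^{-1/5}))$.
\end{corollary}
\begin{proof}
Take $I=[0,ns^3]$ and $\Psi(\cC)=n\mu_\cC(X_{-n})$. By \eqref{eq:first}, $\E\sum\Psi=nw(n)+O(s^{-3})$. By \eqref{eq:dynkin},
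\[
\E\sum\Psi J=n\int_0^{ns^3}\!\!\int_0^\infty p_{n+t+b}(0)\,db\,dt=\frac\gamma2+O(s^{-3}).
\]
Write $\Lambda'=d\Lambda/ds=nw(n)$. Then \eqref{eq:hit1} gives $|\Lambda\Lambda'-\gamma/2|\le\epsilon\Lambda'+O(s^{-2})$. Since $\Lambda$ and $\epsilon$ increase, integration over $[s/2,s]$ gives $(\Lambda+\epsilon)\Lambda\ge cs$. Thus $\Lambda\ge c\sqrt s$, which proves the first claim. It follows that $(\Lambda^2)'=\gamma(1+O(s^{-1/5}))$, which proves the second.
\end{proof}

Next, let $I^+$ and $-I^-$ be closed intervals contained in $\T_A$. For a cluster hit during both $I^-$ and $I^+$, let $u_\cC$ be the last hit in $I^-$ and $v_\cC$ the first hit in $I^+$. Put $J^\pm_\cC=\int_{I^\pm}\mu_\cC(X_t)\,dt$.

\begin{corollary}\label{cor:two}
Let $0\le\Psi(\cC)\le1$, and take sums over the clusters hit during both intervals. If $\Psi(\cC)$ is determined by $\phi$ and the walk during $[u_\cC,v_\cC]$, then
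\begin{equation}\label{eq:two1}
\E\sum\Psi=\frac{1+O(s^{-1/5})}{\gamma s}\,\E\sum\Psi J^-J^++\ngl .
\end{equation}
Without this measurability assumption, for $\eta\in[s^{-1/5},1)$,
\begin{equation}\label{eq:two2}
\E\sum\Psi\le\frac C{\eta^2s}\,\E\sum\Psi J^-J^++\frac{C\eta}s\,\E\sum J^-J^++\ngl .
\end{equation}
\end{corollary}
\begin{proof}
For $I^+$, the weights $J^-$ and $\one\{\cC\text{ is hit during }I^-\}$ are admissible by \eqref{eq:near}, after increasing $A$. The same holds with time reversed. To get \eqref{eq:two1}, apply \eqref{eq:hit1} on $I^+$ to $\Psi J^-$. Then apply it to the reversed walk on $I^-$, with weight $\Psi\one\{\cC\text{ is hit during }I^+\}$. To get \eqref{eq:two2}, write
\[
\Psi\le(\eta\Lambda)^{-2}\Psi J^-J^++\one_{J^-\le\eta\Lambda}+\one_{J^+\le\eta\Lambda},
\]
and bound the last two terms using \eqref{eq:hit2} and \eqref{eq:two1}.
\end{proof}

By \eqref{eq:dynkin}, $\E\sum J^-J^+\le C\iint_{I^-\times I^+}(v-u)^{-2}\,du\,dv$. Hence, by stationarity, any two intervals $I,I'\subset[-ns^A,ns^A]$ at distance at least $ns^{-A}$ satisfy
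\begin{equation}\label{eq:link}
\PP\big(\cG(I)\cap\cG(I')\ne\emptyset\big)\le\frac Cs\iint_{I\times I'}\frac{du\,dv}{(v-u)^2}+\ngl .
\end{equation}
If $0$ is not $\ell$-free, then one of the two linked instants is at distance at least $\ell/2$ from it. So for $\ell\in\T_A$,
\begin{equation}\label{eq:free}
\PP\big(0\text{ is not $\ell$-free in }[-ns^A,ns^A]\big)\le Cs^{-1}\log s .
\end{equation}

\subsection{Proof of Proposition~\ref{prop:hit}}\label{sec:hitproof}
Let $g_t=\int_0^tp_u\,du$ and $U_t^\cC=g_t*\mu_\cC$. Given $\phi$ and the walk up to a stopping time $\sigma\in I$, the mean of $\int_\sigma^{t_2}\mu_\cC(X_t)\,dt$ is $U^\cC_{t_2-\sigma}(X_\sigma)$. The main step is to show that this potential is concentrated. We claim that, uniformly over $b,t\in\T_A$ and vertices $|z|\le1$,
\begin{equation}\label{eq:conc}
\PP\Big(\Big|\sum_{y\in\cG[0,b]}g_t(y-z)\hat\phi_y-\Lambda\Big|>\epsilon\Big)=\ngl .
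\end{equation}
We first finish the proof assuming \eqref{eq:conc}.

Fix $A'\ge A$. Call a vertex $x$ \emph{typical} if $|U_t^{\cC_x}(z)-\Lambda|\le\epsilon$ for all $t\in\T_{A'}$ and all $z$ near $x$. By monotonicity, only the two extreme values of $t$ matter. For $\bar\nu$ satisfying \eqref{eq:nu},
\begin{equation}\label{eq:atyp}
\sum_y\bar\nu(y)\,\E\big[1+|\phi_y|;\,x\lr y,\ x\text{ is atypical}\big]\le Cs^{A-A'/2}n^{-1}.
\end{equation}
To see this, note that $p_b*\bar\nu\le Cs^A(n^{-2}\wedge nb^{-3})$, and so $G*\bar\nu\le Cs^A/n$. The term $y=x$ is harmless. Put $\beta=s^{-A'/4}$. By \eqref{eq:small}, the event $|\phi_x|\wedge|\phi_y|\le\beta$ contributes at most $C\beta^2s^A/n$. By \eqref{eq:dynkin}, the rest is at most
\[
2\beta^{-2}\int_0^\infty\E_x\big[\bar\nu(X_b);\ x\text{ is atypical for }\hat\phi\big]\,db .
\]
The integral over $b\notin\T_{A'}$ is at most $Cs^{A-A'}/n$. The integral over $\T_{A'}$ is $\ngl/n$ by \eqref{eq:conc}. This proves \eqref{eq:atyp}. Without the requirement that $x$ is atypical, the sum is at most $Cs^A/n$, by \eqref{eq:two}.

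Call $\cC$ \emph{spoiled} if it has an atypical vertex near $X(I)$, or if it is hit during $I\cap[t_2-ns^{-A'},t_2]$. Summing the last two bounds over the vertices $x$ near the walk gives
\[
\E\sum\Psi\one_{\rm spoiled}\le Cs^{2A-A'/2}.
\]
Apply \eqref{eq:max} with $K=s$ to dyadic balls of radius up to $n$ about a vertex $z$. This shows that
\begin{equation}\label{eq:Umax}
\PP\Big(\sup_\cC U^\cC_{ns^{A'}}(z)>s^3\Big)=O(n^{-k})\quad\text{for every }k.
\end{equation}
The supremum is at most $(g_{ns^{A'}}*|\phi|)(z)$, whose moments are polynomial in $n$. So spoiled clusters contribute $O(s^{2A+3-A'/2})$ to each of $\Lambda\,\E\sum\Psi$ and $\E\sum\Psi\,U^\cC_{t_2-\sigma}(X_\sigma)$.

If $\cC$ is not spoiled, then $|U^\cC_{t_2-\sigma}(X_\sigma)-\Lambda|\le\epsilon$ at every time $\sigma\in I$ at which it is hit. Since $A'$ is arbitrary, the choice $\sigma=\tau_\cC$ proves \eqref{eq:hit1}. Next let $\sigma=\inf\{t:\int_{t_1}^t\mu_\cC(X_u)\,du>\eta\Lambda\}$. This choice gives
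\[
\E\sum\Psi J\le\eta\Lambda\,\E\sum\Psi+(\Lambda+\epsilon)\,\E\sum\Psi\one_{J>\eta\Lambda}+\ngl .
\]
Comparison with \eqref{eq:hit1} proves \eqref{eq:hit2}.

\begin{proof}[Proof of \eqref{eq:conc}]
We have $0\le\hat\phi_y-|\phi_y|\le\one_{\mathcal L^b_y>0}+\mathcal L^b_y$. Since $G*G$ is bounded, Kac's moment formula shows that $\sum_yG(y)(\hat\phi_y-|\phi_y|)$ has bounded moments of every order. So we may replace $\hat\phi$ by $|\phi|$, at a cost of $s^{1/200}$ and a negligible event.

Let $\mathcal A_0=B(1)$, and let $\mathcal A_j=B(2^j)\setminus B(2^{j-1})$ for $j\geq1$. Put
\[
Y_j=\sum_{y\in\mathcal A_j\cap\cG[0,b]}G(y)|\phi_y|,\qquad\mathcal J=\{j:h^2\le2^j\le\sqrt n/h\}.
\]
By \eqref{eq:mass}, $\E Y_j^2\le Cs$. By Lemma~\ref{lem:loc}, the following hold outside a negligible event.
\begin{itemize}
\item If $2^j<h^2$, then $Y_j$ is unchanged when $[0,b]$ is replaced by $[0,h^5]$.
\item If $2^j>\sqrt n/h$, then $Y_j$ is unchanged when $[0,b]$ is replaced by $[n/h^3,b]$. It vanishes if $2^j>\sqrt n\,h$.
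\item If $j\in\mathcal J$, then $Y_j$ is unchanged when $[0,b]$ is replaced by $I_j=[4^j/h,4^jh]$. Moreover, $\cG(I_j)$ is contained in $\mathcal A_j^*=B(2^jh)\setminus B(2^j/h)$.
\end{itemize}
Apply \eqref{eq:mass} to these shorter intervals with $K=\log h$. It follows that, outside a negligible event, $Y_j\le C_0\log h$ for every $j$. In particular, the indices $j\notin\mathcal J$ contribute at most $C(\log h)^2$ to the sum in \eqref{eq:conc}. For $j\in\mathcal J$ and $y\in\mathcal A_j$, we have $g_t(y-z)=(1+\ngl)G(y)$. It remains to study $\sum_{\mathcal J}Y_j$.

Let $Y_j'$ be computed like $Y_j$, but from $\Gamma(I_j)$ and the loops contained in $\mathcal A_j^*$, and truncated at $C_0\log h$. Then $Y_j'=Y_j$ outside a negligible event, and $\E Y_j'=\E Y_j+\ngl$. Since $\Lambda=\sum_yg_n(y)\E[|\phi_y|;y\in\cG[0,\infty)]$, the first bound in \eqref{eq:first} gives
\[
\sum_{j\in\mathcal J}\E Y_j'=\Lambda+O(\log h).
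\]

Split $\mathcal J$ into residue classes modulo $\lceil3\log_2h\rceil$. Within a class the annuli $\mathcal A_j^*$ are disjoint. Also, the starting time of each interval $I_j$ is at least $h^4$ times the final time of the preceding one. Condition on the walk up to that final time. The law of its position at the start of $I_j$ then changes by $O(h^{-2})$ in expected total variation. Thus the variables $Y'_j$ in a class agree with independent copies outside a negligible event.

By Bernstein's inequality, their sum is within $(\log h)^2(1+\sqrt\Lambda)$ of its mean outside a negligible event. Summing over the classes gives a total error of at most $s^{1/200}+C(\log h)^3(1+\sqrt\Lambda)$, which is at most $\epsilon$ for large $n$.
\end{proof}

\section{Estimates of distance and resistance}\label{sec:dist}
Let $\rho(t)=\E F[0,t]/t$, and write $\rho=\rho(n)$. We will prove that, uniformly over $t\in\T_A$,
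\begin{equation}\label{eq:LLN}
\PP\big(|F[0,t]-\rho t|>\rho t\,s^{-1/25}\big)\le Cs^{-1/25},\qquad\PP\big(F[0,t]>2\rho t\big)=\ngl,
\end{equation}
and that
\begin{equation}\label{eq:flow}
\frac{\rho(2n)}{\rho(n)}=1-\frac{\kappa\log2}{s}+O(s^{-1-c}).
\end{equation}
Multiplying \eqref{eq:flow} over $n=2^k$ shows that $k^\kappa\rho(2^k)$ has a positive finite limit. By \eqref{eq:LLN}, $\rho(t)/\rho(n)\to1$ uniformly for $t\in\T_A$. Hence, for some $c_F'>0$,
\begin{equation}\label{eq:rho}
\rho(n)\sim c_F'(\log n)^{-\kappa}.
\end{equation}

\subsection{The law of large numbers}
Here we prove \eqref{eq:LLN}. We need the rough bound
\begin{equation}\label{eq:apriori}
\rho(n)\ge s^{-9/10}\quad\text{for large }n,
\end{equation}
which is proved at the end of this subsection.

Apply Lemma~\ref{lem:net} to the pieces $[-n,0]$ and $[0,n]$, with $\ell=n/s$. Together with \eqref{eq:free}, it gives $0\le\rho(n)-\rho(2n)\le Cs^{-1}\log s$. Choose $m=2^{-k}n\in[n/(2h),n/h]$. By iteration, $\rho(m)=\rho+O(s^{-1}(\log s)^3)$. Subadditivity gives $\rho(t)\le\rho(m)+m/t$. The roles of $t$ and $n$ can be exchanged, so
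\[
\rho(t)=\rho+O(s^{-1}(\log s)^3),\qquad t\in\T_A.
\]

Cut $[0,t]$ into blocks of length $m$ and one shorter block. Let $F_i$ be the value of $F$ on the $i$th block, and let $S=\sum_iF_i$. Then $S\ge F[0,t]$. By \eqref{eq:apriori}, both $\E S$ and $\E F[0,t]$ equal $\rho t(1+O(s^{-9/100}))$. By the Markov and Chebyshev inequalities, \eqref{eq:LLN} follows once we show that $\operatorname{Var}S=t^2\cdot\ngl$.

By Lemma~\ref{lem:loc}, outside a negligible event, $F_i$ can be computed from the loops within distance $\sqrt m\,h^{1/10}$ of the starting point of the block. If $|i-j|\ge h^{1/2}$, the two corresponding balls are disjoint outside a negligible event. In that case the two local versions are independent given the walk. By translation invariance, their conditional means depend only on the increments in their own blocks. Since $\E F_i^4\le Cm^4$, we get $\operatorname{Cov}(F_i,F_j)\le m^2\cdot\ngl$. The remaining pairs form a negligible fraction of all pairs. This proves \eqref{eq:LLN}.

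\begin{proof}[Proof of \eqref{eq:apriori}]
Since $R\le D$, we may take $F=R$. Put $f=np_n$ and
\begin{equation}\label{eq:Z}
Z=\sum_{y\in\cG[0,n]}f(y)|\phi_y| .
\end{equation}
Apply \eqref{eq:hit1} with $\Psi(\cC)=\sum_yf(y)\mu_\cC(y)$. Here $\E\sum\Psi J=\int_0^n(p_t*G*f)(0)\,dt$ is of order one. The upper bound also holds for translates of $f$. Therefore
\begin{equation}\label{eq:EZ}
\E Z\ge c/\Lambda,\qquad\sup_x\E_xZ\le C/\Lambda.
\end{equation}

Let $n'=n/s$ and $q=\PP(\cG[-n',0]\cap\cG[2,n']=\emptyset)$. Suppose that $\cC$ is first hit during $(k,k+1]$. Then it avoids $\Gamma[0,k]$ and has a vertex $x$ near $X[k,k+1]$. Given the walk up to time $k$, a vertex $x$ is near $X[k,k+1]$ with probability at most $Cp_2(x-X_k)$.

Clusters hit before time $n'+1$ contribute at most $C/s$ to $\E Z$, by \eqref{eq:two}. Vertices $x$ with $|\phi_x|\le s^{-3/10}$ contribute at most $Cs^{-3/5}$, by \eqref{eq:small}. For the rest we use \eqref{eq:dynkin}, and regard the path from $x$ as the walk after time $k+2$. This gives
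\[
\frac c\Lambda\le Cs^{3/10}\sum_{n'\le k\le n}\int_0^\infty\E\big[f(X_{k+2+b});\ \cG[0,k]\cap\cG[k+2,k+2+b]=\emptyset\big]\,db\le Cs^{3/10}(s^{-1}+q).
\]
In the last step we used $f\le Cn^{-2}$ for $b\le n'$. For $b>n'$ we used the Markov property and $G*f\le C/n$. Thus $q\ge cs^{-4/5}$.

Call $k\in4\Z\cap[0,n'-2]$ a cut time if $\cG[0,k]\cap\cG[k+2,n']=\emptyset$ and there are at most $\log s$ jumps in $[k,k+2]$. This has probability at least $q-\ngl$. For a cut time, the at most $C\log s$ edges incident to $X[k,k+2]$ separate $X_0$ from $X_{n'}$ in $\cG[0,n']$. For cut times $k<k'<k''$, the sets $X[k,k+2]$ and $X[k'',k''+2]$ are disjoint. So each edge lies in at most four of these cutsets. The Nash-Williams inequality gives $\rho(n')\ge cs^{-4/5}/\log s$, which implies \eqref{eq:apriori}.
\end{proof}

\subsection{The effect of one cycle}
Here we prove \eqref{eq:flow}. Let
\[
\Delta=F[-n,0]+F[0,n]-F[-n,n]\ge0,\qquad\bar\Delta=\Delta\wedge4\rho n.
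\]
Then $\E\Delta=2n(\rho(n)-\rho(2n))$, and $\E(\Delta-\bar\Delta)=n\cdot\ngl$ by \eqref{eq:LLN}. Put $\ell=ns^{-6}$ and $I^\pm=\pm[\ell,n]$. Let $\mathsf N$ be the number of clusters hit during both $I^-$ and $I^+$. The sums below run over these clusters.

If $0$ is $ns^{-3}$-free in $[-n,n]$, then Lemma~\ref{lem:net} gives $\Delta\le Cns^{-3}$, outside a negligible event. Suppose instead that it is not free and that $\mathsf N=0$. Then, outside a negligible event, $\cG[-\ell,0]$ meets $\cG[ns^{-3}/2,\infty)$, or the time reversal of this happens. By \eqref{eq:first}, this has probability $O(s^{-3})$. Hence
\begin{equation}\label{eq:red}
\E\Delta=\E\sum\bar\Delta/\mathsf N+O(ns^{-3}).
\end{equation}

To use \eqref{eq:two1}, we need a substitute for $\bar\Delta/\mathsf N$ with the right measurability. By a fixed rule, choose vertices $x,y\in\cC$ near $X_{u_\cC}$ and $X_{v_\cC}$ respectively. Put
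\[
\psi(\cC)=\rho(v_\cC-u_\cC)-\Phi\big(\rho(v_\cC-u_\cC),\,F(x,y)\big)\in[0,2\rho n],
\]
where $\rho(v_\cC-u_\cC)$ is a product, and $F(x,y)$ is computed inside $\cC$.

For $u\in I^-$, $v\in I^+$ and $b>0$, write $a=v-u$. Under a measure $\Q_{u,v,b}$, let the walk on $[u,v]$ and a second piece of walk $\Gamma'$ of duration $b$, running from $X_u$ to $X_v$, together form a random walk bridge of duration $a+b$ returning to its starting point. Outside $[u,v]$ the increments of the walk are unconditioned, and the field $\phi$ is independent. Let $\hat\phi$ be formed with the local time of $\Gamma'$. By \eqref{eq:dynkin}, for any non-negative function $\Psi$ of the cluster, of $|\phi|$ and of the walk,
\begin{equation}\label{eq:palm}
\E\sum\Psi J^-J^+=\int_{I^-}\int_{I^+}\int_0^\infty p_{a+b}(0)\,\Q_{u,v,b}[\Psi]\,db\,dv\,du .
\end{equation}
On the right, $\Psi$ is evaluated for the field $\hat\phi$ and its cluster $\cG(\Gamma')$.

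The measure $p_{a+b}(0)\,db\,dv\,du$ has mass $O(\log s)$. Put $\delta=s^{-1/200}$. Call $(u,v,b)$ \emph{regular} if $b\le a/\delta$ and the five durations $n-|u|$, $|u|$, $v$, $n-v$, $b$ are all at least $\delta a$. The irregular triples have mass $O(\delta\log s)$. We claim that for regular triples, with $\Q_{u,v,b}$-probability at least $1-Cs^{-1/100}$,
\begin{equation}\label{eq:cycle}
\mathsf N=1,\quad\text{and both $\bar\Delta$ and $\psi$ equal }\rho\cdot(a-\Phi(a,b))+O(\rho ns^{-1/25}).
\end{equation}

Assume \eqref{eq:cycle} for now. For $\Psi=|\bar\Delta/\mathsf N-\psi|/(4\rho n)$, it gives $\E\sum\Psi J^-J^+\le C\delta\log s$. By \eqref{eq:two2} with $\eta=s^{-1/1000}$, we may therefore replace $\bar\Delta/\mathsf N$ by $\psi$ in \eqref{eq:red}, with error $O(\rho ns^{-1-c})$. By \eqref{eq:apriori}, this also absorbs the error in \eqref{eq:red}. Now \eqref{eq:two1}, \eqref{eq:palm} and \eqref{eq:cycle} give
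\[
\E\Delta=\frac\rho s\int_{-n}^0\int_0^n\int_0^\infty\frac{a-\Phi(a,b)}{(a+b)^3}\,db\,dv\,du+O(\rho ns^{-1-c}).
\]
By \eqref{eq:kappa}, the integral equals $\kappa\iint(v-u)^{-1}\,dv\,du=2n\kappa\log2$. This proves \eqref{eq:flow}.

\begin{proof}[Proof of \eqref{eq:cycle}]
Let $e_1,\dots,e_4$ be the pieces $[-n,u]$, $[u,0]$, $[0,v]$, $[v,n]$ of the walk, and let $e_5=\Gamma'$. Define $\cG_i$, $F_i$ and linking using $\phi$, and not $\hat\phi$. If one of $e_2,e_3,e_5$ is omitted, the increments of the other pieces have density at most
\[
C(\delta a)^{-3}/p_{a+b}(0)\le C\delta^{-6}
\]
with respect to unconditioned increments. So our estimates for the walk apply to each of the concatenations $e_1e_2e_3e_4$, $e_1e_5e_4$, $e_2e_5$ (joined at $u$) and $e_3e_5$ (joined at $v$), with probabilities multiplied by $C\delta^{-6}$. Every pair of pieces appears in one of these concatenations.

Take $\ell_1=ns^{-8}$. By \eqref{eq:free} and \eqref{eq:LLN}, the following hold except with probability $C\delta^{-6}s^{-1/25}=Cs^{-1/100}$. All junctions in these concatenations are $\ell_1$-free, so the five pieces satisfy the hypothesis of Lemma~\ref{lem:net} with $L\le C\ell_1$. Also, each $F_i$ is $\rho(1+O(s^{-1/25}))$ times the duration of $e_i$.

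For the field $\hat\phi$, the networks belonging to $[-n,0]$, $[0,n]$ and $[-n,n]$ are $\cG_1\cup\cG_2\cup\cG_5$, $\cG_3\cup\cG_4\cup\cG_5$ and $\bigcup_i\cG_i$. By Lemma~\ref{lem:net}, the three values of $F$ are, up to $O(\ell_1)$,
\[
F_1+F_2,\qquad F_3+F_4,\qquad F_1+\Phi(F_2+F_3,F_5)+F_4 .
\]
Since $\Phi$ is monotone and homogeneous, this gives the claim for $\bar\Delta$. No cluster of $\phi$ is hit during both $I^-$ and $I^+$, so $\mathsf N=1$. The walk hits $\cC=\cG_5$ only within time $\ell_1$ of $u$ or $v$. So $u_\cC\in[u,u+\ell_1]$ and $v_\cC\in[v-\ell_1,v]$.

For the claim about $\psi$, it remains to compare $F(x,y)$ with $F_5$. Put $\ell_2=ns^{-7}$. Consider pairs of vertices $x',z$ in one cluster of $\phi$, with $x'$ near $X[u,u+\ell_1]$ and $z$ near the path $e_5$. By \eqref{eq:near} and \eqref{eq:two}, the expected number of such pairs with $z$ near the part of $e_5$ after time $\ell_2$ is at most $C\delta^{-6}\ell_1/\ell_2$. By \eqref{eq:long}, the same bound holds for pairs with $z$ near the part before time $\ell_2$ and $D(x',z)>\ell_2$.

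If there is no pair of either kind, then $x$ is within distance $C\ell_2$ of $X_u$ inside $\cG_5$. The same argument applies to $y$ and $X_v$. Thus $F(x,y)=F_5+O(\ell_2)$, which completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:dist}}\label{sec:bridge}
Let $n=|x|^2$, and let $\Q^x$ be the probability measure $G(x)^{-1}\int_0^\infty\PP_0(\,\cdot\,;X_b=x)\,db$. By \eqref{eq:dynkin}, the law of $\cC_0$ given $0\lr x$ is the law of $\cG[0,b]$ under $\Q^x$, tilted by $W=(\hat\phi_0\hat\phi_x)^{-1}$. The holding-time bounds show that $W$ is bounded in $L^{3/2}$. By the local limit theorem, $b/n$ converges in law to $\zeta$ under $\Q^x$.

Condition on $b$, with $b/n$ in a compact subset of $(0,\infty)$. The two ends of the bridge converge to independent walks. The expected time spent at $\{0,x\}$ during $[k,b-k]$ is $O(k^{-2})$. The fields around $0$ and $x$ become independent. So $W$ has a limit law that does not depend on $b/n$, and the tilt does not change the limit of $b/n$. The same argument shows that $\PP_{\rm IIC}$ exists, and that under it $\cC_0$ has the law of
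\begin{equation}\label{eq:IIC}
\cI=\cG[0,\infty)\quad\text{tilted by }(\phi_0^2+2\mathcal L_0^\infty)^{-1/2}\in L^{3/2}.
\end{equation}

By \eqref{eq:rho}, it remains to show that $F[0,b]/(\rho b)\to1$ in probability for such bridges. Cut the bridge at times $\delta b$ and $(1-\delta)b$, where $\delta=s^{-1/200}$. Two consecutive pieces have density at most $C\delta^{-3}$ with respect to an unconditioned walk. So \eqref{eq:free}, with $\ell=ns^{-3}$, and \eqref{eq:LLN} apply to them.

The first piece and the reversed last piece have bounded density with respect to independent walks from $0$ and $x$. By \eqref{eq:near} and \eqref{eq:two}, they contain linked instants with probability at most $C(\delta b)^2G(x)\le C\delta^2$. Lemma~\ref{lem:net} now shows that, with probability tending to one, $F[0,b]$ is the sum of the values on the three pieces up to $O(\ell)$. This sum is $(1+o(1))\rho b$.\qed

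\section{Random walk on the incipient infinite cluster}\label{sec:rw}
In this section we prove \eqref{eq:AO}. By \eqref{eq:IIC} and H\"older's inequality, we may work with $\cI$ under the untilted measure. We take $F=R$ and put
\[
r=\rho n\asymp ns^{-1/3},\qquad V=n^2/\Lambda\asymp n^2s^{-1/2}.
\]
Write $R_\cI$ for resistance in $\cI$. We claim that for $1\le K\le s$,
\begin{align}
\PP\big(R_\cI(0,\cI\setminus\cG[0,2n])<r/2\big)&\le Cs^{-1/25},\label{eq:R}\\
\PP\big(|\cG[0,n]|>CKV\big)&\le CK^{-1/2},\label{eq:Vup}\\
\PP\big(|\{y\in\cI:R_\cI(0,y)\le CKr\}|<cV\big)&\le CK^{-1}.\label{eq:Vlow}
\end{align}

We first deduce \eqref{eq:AO}, by a standard argument in the spirit of \cite{BJKS}. Given $m$, choose $n$ with $rV\asymp m$. Then $V\asymp m^{2/3}(\log m)^{1/18}$. Let $q_k(y)$ be the probability that the walk on $\cI$ is at $y$ after $k$ steps, divided by the degree of $y$. Put $\chi=\sum_k(1-1/m)^kq_k$.

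The resolvent equation shows that the Dirichlet energy of $\chi$ is at most $2\chi(0)$. Also $\sum_y\chi(y)\le m$. Outside the event in \eqref{eq:Vlow}, there is therefore a vertex $y$ with $\chi(y)\le Cm/V$ and $(\chi(0)-\chi(y))^2\le CKr\chi(0)$. This gives $\sum_{k\le2m}q_k(0)\le C\chi(0)\le CKr$. Since $q_{2k}(0)$ is non-increasing, $\mathsf p_{2m}\le CK/V$.

For the lower bound, let $S=\cG[0,2K^2n]$, and apply \eqref{eq:R} and \eqref{eq:Vup} at the scales $K^2n$ and $2K^2n$. With probability at least $1-CK^{-1/2}-Cs^{-1/25}$, we have $r':=R_\cI(0,\cI\setminus S)\ge K^2r/4$ and $|S|\le CK^5V$. Let $\tau$ be the exit time from $S$. Since $r'$ is the Green's function at $0$ of the walk killed at $\tau$,
\[
r'\le\sum_{k<m}q_k(0)+r'\,\PP(\tau>m\mid\cI).
\]
For large $K$, it follows that the walk is in $S$ at time $m$ with probability at least $1/2$. By Cauchy--Schwarz, $\mathsf p_{2m}\ge c/|S|\ge cK^{-5}/V$. This proves \eqref{eq:AO}.

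\subsection{Proof of \eqref{eq:R}}
By \eqref{eq:free} and \eqref{eq:first}, the time $n$ is $ns^{-3}$-free in $[0,\infty)$ except with probability $Cs^{-1}\log s$. Contract its window as in Lemma~\ref{lem:net}. The resulting point separates $0$ from $\cI\setminus\cG[0,2n]$. Its resistance to $0$ is at least $F[0,n]-Cns^{-3}$. Now apply \eqref{eq:LLN}.

\subsection{Proof of \eqref{eq:Vup}}
The exploration martingale controls the capacity of the clusters, and we convert capacity into volume. Let $N=s^2\sqrt n$. By Lemma~\ref{lem:loc}, $\cG[0,n]\subset B(N)$ except with probability $Cs^{-3}$. Let $\sum'$ run over the clusters that are contained in $B(N)$ and hit during $[0,n]$.

Put $T=K(n/\Lambda)^2$. The weight $T^{-1}(\capa(\cC)\wedge T)\one_{\cC\subset B(N)}$ is admissible, with $\nu=T^{-1}\one_{B(N)}$. By \eqref{eq:hit1} and Lemma~\ref{lem:cap},
\[
\E{\sum}'\,\frac{\capa(\cC)\wedge T}T\le\frac{Cn}{\Lambda\sqrt T}+\ngl\le CK^{-1/2}.
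\]
Hence $\sum'\capa(\cC)<T$ except with probability $CK^{-1/2}$.

Next we use the identity $\mu(\cC)=\sum_xe_\cC(x)(G*\mu_\cC)(x)$. Define typical vertices as in Section~\ref{sec:hitproof}, with $A'=50$. By \eqref{eq:max} and \eqref{eq:Umax}, outside a negligible event, every cluster $\cC\subset B(N)$ satisfies $G*\mu_\cC\le U^\cC_{ns^{A'}}+1\le2s^3$ on $B(N)$. In that case
\[
\mu(\cC)\le2\Lambda\capa(\cC)+2s^3\,|\{x\in\cC:x\text{ is atypical}\}|.
\]
Apply \eqref{eq:atyp} with $\bar\nu=n^{-2}\one_{B(2N)}$ and $A=13$. By translation invariance, and summing over the vertices near $X[0,n]$, the expected number of atypical vertices in our clusters is at most $Cn^2s^{-12}$. So $\sum'\mu(\cC)\le3KV$ except with probability $CK^{-1/2}$.

Finally, we compare $\mu(\cC)$ with $|\cC|$. Let $\beta=\E|\phi_0|/G(0)$. The variables $\xi_x=\operatorname{sign}(\phi_x)-\beta\phi_x$ have no Hermite components of order below three. So $|\E\xi_x\xi_y|\le CG(x-y)^3$, which is summable. Write $B=B(3N)$ and $\xi(\cC)=|\cC\cap B|-\beta\mu(\cC\cap B)$. The independence of the signs gives
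\[
\E\sum_\cC\xi(\cC)^2=\E\Big(\sum_{x\in B}\xi_x\Big)^2\le CN^6.
\]
Also $\E\sum_\cC|\cC\cap B|^2\le CN^8$, by \eqref{eq:two}. Averaging over the roots in $B(N)$ and applying Cauchy--Schwarz, we get
\[
\E\Big[\big||\cC_0|-\beta\mu(\cC_0)\big|;\ \operatorname{diam}\cC_0\le2N\Big]\le CN^{-6}\,\E\sum_\cC|\cC\cap B|\,|\xi(\cC)|\le CN.
\]
Thus $\E\sum'\big||\cC|-\beta\mu(\cC)\big|\le CnN=V\cdot\ngl$, and \eqref{eq:Vup} follows.

\subsection{Proof of \eqref{eq:Vlow}}
For $I=[t,t+n]$, let $\mathfrak E(I)$ be the event that at least $c_1V$ vertices of $\cG(I)$ are within resistance $K_0r$ of $X_t$ in $\cG(I)$. We claim that for suitable constants $c_1$ and $K_0$,
\begin{equation}\label{eq:pos}
p:=\PP(\mathfrak E[0,n])\ge c .
\end{equation}
Assume this, and let $I_i=[2in,(2i+1)n]$ for integers $0\le i<K$. Given the walk, the event $\mathfrak E(I)$ is increasing in $|\phi|$. Its conditional probability depends only on the increments during $I$. Explore $\cG(I_i)$ and use domination and \eqref{eq:link}. For $i\ne j$, this gives
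\[
\PP\big(\mathfrak E(I_i)\cap\mathfrak E(I_j)\big)\le p^2+\PP\big(\cG(I_i)\cap\cG(I_j)\ne\emptyset\big)\le p^2+C/s.
\]
By Chebyshev's inequality, some $\mathfrak E(I_i)$ occurs except with probability $C/K$. By \eqref{eq:LLN}, $R_\cI(0,X_{2in})\le4Kr$ for all $i$, outside a negligible event. This proves \eqref{eq:Vlow}.

\begin{proof}[Proof of \eqref{eq:pos}]
Recall $f=np_n$ and $Z$ from \eqref{eq:Z}. Write $Z=\sum Z_\cC$, where $Z_\cC=\sum_yf(y)\mu_\cC(y)$ and the sum runs over the clusters hit during $[0,n]$. We first bound $\E Z^2$.

Given the walk, explore $\cK=\overline{\cG[0,n]}$ with observable $\sum_yf(y)\phi_y$. The field vanishes on $\partial\cK$, so the martingale ends at $M_\cK=\sum\pm Z_\cC$, with independent signs. Since $G*f\le C/n$, \eqref{eq:QV} gives
\[
\E\sum Z_\cC^2=\E Q_\cK\le C\,\PP\big(\cG(-\infty,-n]\cap\cG[0,n]\ne\emptyset\big)\le C/s.
\]
In the last step we used \eqref{eq:link} on $[-ns^3,-n]$, and \eqref{eq:first} for earlier times.

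For the off-diagonal terms, order each pair of clusters by their hitting times. Condition on the earlier cluster and on the walk up to its hitting time. By domination, the later clusters contribute at most $\sup_x\E_xZ$ on average. So \eqref{eq:EZ} gives $\E Z^2\le C/\Lambda^2$. By the Paley--Zygmund inequality, $\PP(Z\ge c/\Lambda)\ge c$.

Call a vertex $y\in\cG[0,n]$ \emph{bad} if $|\phi_y|>K_0$, or if its resistance to $0$ in $\cG[0,n]$ exceeds $K_0r$. Let $Z^*_\cC$ be the contribution of the bad vertices to $Z_\cC$. We bound $\E\sum Z^*_\cC J_\cC$ using \eqref{eq:dynkin}. Vertices of the first kind contribute at most $C\E[\phi_0^2;|\phi_0|>K_0]$, by Gaussian regression. For the second kind, join the path in \eqref{eq:dynkin} to the walk at the time $t\le n$ counted by $J_\cC$. By Rayleigh monotonicity, their contribution is at most
\[
\int_0^n\int_0^\infty\E\big[f(X_{t+b});\ F[0,t+b]>K_0r\big]\,db\,dt\le CK_0^{-1/2}.
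\]
To obtain the last bound, drop the event when $b>K_0^{1/4}n$. For smaller $b$, use $f\le Cn^{-2}$ and Markov's inequality.

Now apply \eqref{eq:hit2} to the admissible weight $Z_\cC$, with $\eta=K_0^{-1/4}$. For large $n$,
\[
\E\sum Z^*_\cC\le(\eta\Lambda)^{-1}\,\E\sum Z^*_\cC J_\cC+\E\sum Z_\cC\one_{J_\cC\le\eta\Lambda}\le CK_0^{-1/4}/\Lambda .
\]
Choose $K_0$ large. Then, with probability bounded below, the vertices that are not bad contribute at least $c/\Lambda$ to $Z$. Each contributes at most $CK_0n^{-2}$, so there are at least $c_1V$ of them.
\end{proof}

\end{document}
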